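# Nontrivial Communication Complexity Beyond Tsirelson's Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Perfect Popescu–Rohrlich boxes collapse communication complexity: with them, one bit of communication computes any Boolean function. It has been asked whether such a collapse begins exactly at Tsirelson's quantum bound. We show that in general it does not. We study the index box with $N$ entries, which is the noisy Popescu–Rohrlich box when $N=2$ and is quantum exactly when its bias is at most $1/\sqrt N$. We prove that its collapse threshold is of order $1/\sqrt{\log N}$, and that this threshold strictly exceeds the quantum value for every $N\ge 8$. Hence there are boxes that violate Tsirelson's bound by an arbitrarily large factor, and violate information causality, while the inner product function still needs linear communication under all adaptive wirings. We obtain the collapse by mixing weakly correlated bits into Gaussian variables, and the lower bound from a hypercontractive inequality for wirings.

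## I. Introduction

Quantum correlations are stronger than classical ones but weaker than the no-signalling principle allows [1], [2]. A well-known proposal for explaining this gap comes from communication complexity. Any Boolean function can be written as
$$\bigoplus_{j=1}^K g_j(x)h_j(y),$$
and a Popescu–Rohrlich (PR) box converts each product into the XOR of two locally held bits. With perfect boxes, Alice therefore needs to send only the parity of her bits [3]. Shared entanglement causes no such collapse, since the inner product function still needs linear communication [4].

If each box has bias $\beta<1$, the protocol above has bias only $\beta^K$. Brassard et al. [5] used error correction to restore the collapse for $\beta>\sqrt{2/3}$. The quantum limit is $1/\sqrt2$, and they asked whether the collapse extends down to it. Further collapsing boxes were found in [6], [7]. Shutty, Wootters and Hayden [8] constructed a game in which every super-quantum success probability causes a collapse.

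Less is known in the other direction. The limitations proved in [8], [9] concern restricted classes of protocols. For unrestricted protocols, the strongest result we know is that the *almost quantum* correlations do not collapse communication complexity [10]. These correlations obey Tsirelson's bound in every XOR game, so they leave two questions open:

- Does every non-quantum XOR box collapse communication complexity?
- Does every box that violates information causality [11] do so?

In this work we answer both questions in the negative. We consider the box underlying information causality, in which Alice enters a table of $N$ bits and Bob enters an index. We locate its collapse threshold up to a factor of about $2.07$ for large $N$. The threshold exceeds the quantum value by a factor of order $\sqrt{N/\log N}$. The case $N=2$ is not settled here.

The proof rests on two results. The first says that a box collapses communication complexity if and only if it can amplify a weak *Gaussian* correlation. We borrow its main idea from the worst-case noise theorem of Shomorony and Avestimehr [12]. When all parties apply one orthogonal transform to many independent copies, second moments are preserved and the variables become nearly Gaussian. A scheme designed for Gaussians, with finite reading precision, then applies. We combine this with the recursive amplification of [5]; see also [8] on the relation between amplification and reliable computation. Mixing is useful because bits all have the same magnitude and Gaussians do not. Bob can use the index box to select his largest variable, which gains a factor of order $\sqrt{\log N}$.

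The second result says that adaptive wiring cannot gain more than this order per box. It is a spectral lower bound in the style of [13]. Its new ingredient is an inequality, derived from Bonami's two-point inequality [14], that holds however the boxes are ordered.

Section II gives the model and Section III states the results. Section IV proves them for index boxes, Section V treats general XOR games, and Section VI lists what remains open.

## II. Problem Setup and Definitions

We write $[N]=\{1,\dots,N\}$.

**Definition 1.** A *box* is a conditional distribution $P(a,b|s,t)$ on finite alphabets in which the marginal of $a$ does not depend on $t$ and the marginal of $b$ does not depend on $s$. Alice enters $s$ and receives $a$. Bob enters $t$ and receives $b$. An *XOR box* has $a,b\in\{\pm1\}$ and
$$P(a,b|s,t)=\tfrac14\big(1+ab\,C(s,t)\big).$$

By Tsirelson's theorem [2], an XOR box is quantum if and only if $C(s,t)=\langle\alpha_s,\gamma_t\rangle$ for vectors of norm at most one.

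**Definition 2.** For $N\ge2$ and $\beta\in[0,1]$, the *index box* $I(N,\beta)$ is the XOR box with $s\in\{\pm1\}^N$, $t\in[N]$ and $C(s,t)=\beta s_t$.

**Example 1.** If Alice multiplies her output by $s_1$, then $I(2,\beta)$ becomes the PR box with success probability $(1+\beta)/2$, with $s_1s_2$ as her input.

**Example 2.** The box $I(N,\beta)$ is quantum for $\beta\le N^{-1/2}$, with $\alpha_s=\beta s$ and $\gamma_t=e_t$. For larger $\beta$ it is not quantum (see Section V), and it violates information causality.

To see the violation, follow [11] and arrange the boxes in an $N$-ary tree of depth $d$. Alice uses the outputs of each level as the tables of the next, and sends her output at the root. Bob can then guess any one of her $N^d$ uniform bits with bias $\beta^d$. The sum of the corresponding mutual informations is at least $(N\beta^2)^d/(2\ln2)$ bits. This is unbounded in $d$, whereas information causality allows one bit.

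The parties may use their boxes in any order, and their orders need not agree.

**Definition 3.** A *wiring* of $K$ boxes is a decision tree for one party. At each node the party picks an unused box and an input for it, and then branches on the output. Every branch uses all $K$ boxes.

Let $s_j(\mathbf a)$ be Alice's input to box $j$ on the branch with outputs $\mathbf a$, and define $t_j(\mathbf b)$ likewise for Bob. The outputs have joint law
$$\Pr[\mathbf a,\mathbf b]=\prod_{j=1}^K P\big(a_j,b_j\,|\,s_j(\mathbf a),t_j(\mathbf b)\big).\tag{1}$$

**Definition 4.** In an *$m$-bit protocol*, Alice and Bob hold inputs $x$ and $y$, shared randomness, and any finite number of independent copies of a box. They exchange $m$ bits interactively. Every action of a party may depend on everything that party has seen. At the end Bob outputs $O\in\{\pm1\}$.

Private randomness is treated as shared randomness that the other party ignores.

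*Remark:* Fix the shared randomness and a transcript $z\in\{0,1\}^m$. If a party takes the other's messages from $z$, its behavior is a wiring. Let $F_z\in\{0,1\}$ indicate that Alice's own messages agree with $z$. Let $G_z\in\{0,\pm1\}$ be the corresponding indicator for Bob, multiplied by his output. Then
$$E[O\,|\,x,y]=\sum_{z\in\{0,1\}^m}E[F_zG_z\,|\,x,y],\tag{2}$$
where each term is computed from (1), without communication.

**Definition 5.** A box *collapses* communication complexity if there are constants $m$ and $\epsilon>0$ with the following property. For every $n$ and every $f:\{0,1\}^n\times\{0,1\}^n\to\{\pm1\}$, some $m$-bit protocol satisfies
$$f(x,y)\,E[O\,|\,x,y]\ge\epsilon\quad\text{for all }x,y.$$
We let $\beta_c(N)$ be the infimum of the $\beta$ for which $I(N,\beta)$ collapses communication complexity.

This infimum is a threshold, since the parties can always add noise to a box.

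**Definition 6.** Let $X,Y\in\mathbb R^k$ be jointly Gaussian standard vectors with $E[XY^T]=\rho I$. A *Gaussian strategy* is a protocol without communication in which Alice holds $X$, Bob holds $Y$, and they output signs $A$ and $B$. We require *finite reading precision*: each party uses its vector only through a finite partition of $\mathbb R^k$ into Borel cells with Lebesgue-null boundaries.

Write $c(X,Y)=E[AB\,|\,X,Y]$ and $\varphi(\rho)=E_\rho[c(X,Y)]$. Since $c$ is bounded, we may differentiate the Gaussian density under the integral to get
$$\varphi'(0)=E_0\big[\langle X,Y\rangle\,c(X,Y)\big].\tag{3}$$
The *Gaussian gain* $\kappa(P)$ of a box is the supremum of $\varphi'(0)$ over all $k$ and all Gaussian strategies that use copies of $P$.

## III. Main Result

Let $Z_1,\dots,Z_N$ be independent standard Gaussians, and define
$$M_N=E\max_{t\in[N]}|Z_t|,\qquad \beta_0(N)=\max_{q\ge2}\ \frac{N^{-1/q}}{\sqrt{q-1}}.$$

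**Theorem 1 (Collapse Threshold of the Index Box).** *For every $N\ge2$,*
$$\beta_0(N)\le\beta_c(N)\le\frac{\sqrt{\pi/2}}{M_N}.$$
*In particular, $\beta_c(N)>N^{-1/2}$ for every $N\ge8$, and as $N\to\infty$,*
$$\frac{1}{\sqrt{2e\ln N}}\le\beta_c(N)\le\big(1+o(1)\big)\frac{\sqrt\pi}{2\sqrt{\ln N}}.$$

Together with Example 2, this answers both questions of Section I. We derive it from the next two theorems.

**Theorem 2.** *A box $P$ collapses communication complexity if and only if $\kappa(P)>1$. In that case one bit of communication suffices, and $\kappa(P)=\infty$.*

For $f:\mathcal X\times\mathcal Y\to\{\pm1\}$, let $\sigma(f)=\|f\|/\sqrt{|\mathcal X||\mathcal Y|}$, where $\|f\|$ is the operator norm of the matrix of $f$.

**Theorem 3.** *Let $q\ge2$ and $\beta\le(q-1)^{-1/2}N^{-1/q}$. For independent uniform $x$ and $y$, every $m$-bit protocol that uses copies of $I(N,\beta)$ satisfies*
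$$\big|E[f(x,y)\,O]\big|\le2^m\,\sigma(f)^{2/q}.$$
*In particular, computing $(-1)^{x\cdot y}$ on $n$-bit inputs with bias $\epsilon$ requires $m\ge n/q-\log_2(1/\epsilon)$.*

The phenomenon is not special to the index box.

**Theorem 4 (General XOR Games).** *Let $\Gamma:\mathcal S\times[N]\to\{\pm1\}$ and suppose that $\sigma(\Gamma)<\beta\le\beta_0(N)$. Then the XOR box with $C=\beta\Gamma$ violates Tsirelson's bound for the game $\Gamma$ with uniform questions, and does not collapse communication complexity.*

## IV. Proof of Main Result for Index Boxes

Subsections A and B prove Theorem 2. Subsections C and D prove Theorem 3. Subsection E combines them.

Throughout, a *$\rho$-pair* is a pair of uniform signs $(A,B)$ with $E[AB]=\rho$, where Alice holds $A$ and Bob holds $B$. Its law is determined by $\rho$.

### A. Mixing turns correlated bits into correlated Gaussians

Fix $k$, and let $\ell\ge k$ be a power of two. Let $H$ be the $k\times\ell$ matrix formed by the first $k$ rows of an orthogonal Hadamard matrix. Thus $HH^T=I$, and all entries of $H$ are $\pm\ell^{-1/2}$. Given $\ell$ independent $\rho$-pairs $(A_i,B_i)$, the parties compute
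$$X^{(\ell)}=H(A_1,\dots,A_\ell)^T,\qquad Y^{(\ell)}=H(B_1,\dots,B_\ell)^T.$$
This requires no knowledge of $\rho$.

**Lemma 1.** *For $|\rho|<1$, the pair $(X^{(\ell)},Y^{(\ell)})$ converges in distribution to the pair $(X,Y)$ of Definition 6.*

*Proof.* Fix $\alpha,\gamma\in\mathbb R^k$, not both zero. Then
$$\langle\alpha,X^{(\ell)}\rangle+\langle\gamma,Y^{(\ell)}\rangle=\sum_{i=1}^\ell\big[(H^T\alpha)_iA_i+(H^T\gamma)_iB_i\big].$$
The summands are independent and centered. Because $HH^T=I$, their variances add up to $|\alpha|^2+|\gamma|^2+2\rho\langle\alpha,\gamma\rangle$, which is positive and does not depend on $\ell$.

Each summand is bounded by $(\|\alpha\|_1+\|\gamma\|_1)/\sqrt\ell$, so Lindeberg's condition holds. Lindeberg's theorem and the Cramér–Wold device [16] give the claim. ∎

### B. Amplification is decided on Gaussian inputs

We now run a Gaussian strategy on the mixed bits.

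**Lemma 2.** *Suppose $\kappa(P)>1$. There are $\lambda>1$ and $\rho_0\in(0,1)$ such that the following holds for every $\rho\in(0,\rho_0]$. For some $\ell$ and some $\rho'\ge\lambda\rho$, a single protocol without communication turns $\ell$ independent $\eta\rho$-pairs into one $\eta\rho'$-pair, for both $\eta=1$ and $\eta=-1$.*

*Proof.* Choose a Gaussian strategy and a number $\lambda$ with $\varphi'(0)>\lambda>1$. Choose $\rho_0\in(0,1)$ so that
$$\tfrac12\big(\varphi(\rho)-\varphi(-\rho)\big)>\lambda\rho\qquad\text{for }0<\rho\le\rho_0.$$

Let $\varphi_\ell(\rho)=E[c(X^{(\ell)},Y^{(\ell)})]$. The function $c$ is constant on each of finitely many products of cells. The boundaries of these products are Lebesgue-null, and $(X,Y)$ has a density. Lemma 1 and the portmanteau theorem [16] therefore give $\varphi_\ell(\pm\rho)\to\varphi(\pm\rho)$. For the given $\rho$, we can thus fix $\ell$ such that
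$$\rho':=\tfrac12\big(\varphi_\ell(\rho)-\varphi_\ell(-\rho)\big)\ge\lambda\rho.$$

The protocol uses two independent shared uniform signs $r$ and $r'$. Alice multiplies all her input bits by $r$. Both parties mix their bits and run the Gaussian strategy. Alice then multiplies her output by $rr'$, and Bob multiplies his by $r'$.

The sign $r'$ makes both outputs uniform. Their correlation is $E[r\,\varphi_\ell(r\eta\rho)]=\eta\rho'$. ∎

*Proof of Theorem 2.* Suppose that $\kappa(P)>1$, and fix $f$ on $n$-bit inputs. The parties first create a very weak pair, as in [5]. They share a uniform $y'\in\{0,1\}^n$ and a uniform sign $r$. Alice outputs $rf(x,y')$. Bob outputs $r$ if $y'=y$, and a fresh uniform sign otherwise. This is an $\eta2^{-n}$-pair with $\eta=f(x,y)$.

Now suppose that they can create an $\eta\rho$-pair, where $0<\rho\le\rho_0$ does not depend on $(x,y)$. By repeating the construction with fresh boxes and fresh randomness, they obtain as many independent copies as Lemma 2 needs. They can therefore create an $\eta\rho'$-pair with $\rho'\ge\lambda\rho$, and $\rho'$ again does not depend on $(x,y)$.

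After finitely many rounds the magnitude of the correlation exceeds $\rho_0$. Alice sends her sign, and Bob outputs its product with his own. Definition 5 holds with $m=1$ and $\epsilon=\rho_0$.

Conversely, suppose that $P$ collapses communication complexity with constants $m$ and $\epsilon$. For odd $k$, take a protocol for $f(x,y)=\operatorname{sgn}\langle x,y\rangle$ on $\{\pm1\}^k\times\{\pm1\}^k$. We remove its communication by drawing the transcript $z$ uniformly from the shared randomness. The parties output $F_z$ and $G_z$, each replacing a zero by a fresh uniform sign. By (2), their correlation $c(x,y)$ satisfies
$$f(x,y)\,c(x,y)\ge2^{-m}\epsilon.$$

Applying this protocol to the sign vectors $x$ of $X$ and $y$ of $Y$ gives a Gaussian strategy. At $\rho=0$, the magnitudes of the coordinates are independent of all the signs and have mean $\sqrt{2/\pi}$. Hence (3) gives
$$\varphi'(0)=\frac2\pi E\big[\langle x,y\rangle c(x,y)\big]\ge\frac2\pi\,2^{-m}\epsilon\,E|\langle x,y\rangle|.$$
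The right side tends to infinity with $k$, so $\kappa(P)=\infty$. ∎

### C. Expanding a pair of wirings

Fix two wirings of $K$ copies of $I(N,\beta)$, and output functions $F(\mathbf a)$ and $G(\mathbf b)$ with values in $[-1,1]$. Write $s_{j,t}(\mathbf a)$ for entry $t$ of the table $s_j(\mathbf a)$.

A *pattern* is a pair $(S,\tau)$ with $S\subseteq[K]$ and $\tau\in[N]^S$. For uniform $\mathbf a$ and $\mathbf b$, define
$$u(S,\tau)=E\Big[F(\mathbf a)\prod_{j\in S}a_j\,s_{j,\tau_j}(\mathbf a)\Big],$$
$$v(S,\tau)=E\Big[G(\mathbf b)\prod_{j\in S}b_j\,\mathbf 1\{t_j(\mathbf b)=\tau_j\}\Big],$$
$$\mu(S,\tau)=\Pr\big[t_j(\mathbf b)=\tau_j\text{ for all }j\in S\big].$$
Expanding the product in (1) gives
$$E[FG]=\sum_{(S,\tau)}\beta^{|S|}\,u(S,\tau)\,v(S,\tau).\tag{4}$$

For an array $w$ indexed by patterns and a full assignment $\mathbf t\in[N]^K$, let
$$\|w\|_{\mathbf t}^2=\sum_{S\subseteq[K]}w(S,\mathbf t_S)^2,$$
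where $\mathbf t_S$ is the restriction of $\mathbf t$ to $S$.

We bound the two parties separately. This is why their orders need not agree.

**Lemma 3.** *For every $\mathbf t\in[N]^K$, we have $\|u\|_{\mathbf t}\le1$.*

*Proof.* Let $\xi_j=a_j\,s_{j,t_j}(\mathbf a)$. We can recover $\mathbf a$ from $\xi$ by descending Alice's tree. At each node the box $j$ and its table are known from the earlier outputs, and then $a_j=\xi_js_{j,t_j}$.

So $\mathbf a\mapsto\xi$ is a bijection of $\{\pm1\}^K$. The numbers $u(S,\mathbf t_S)$ are the Fourier coefficients of $F$ as a function of $\xi$, and Parseval's identity applies. ∎

The next lemma measures what Bob gains by choosing his indices adaptively. Note that $v(S,\tau)=0$ whenever $\mu(S,\tau)=0$. Such terms are omitted from the sum.

**Lemma 4.** *Let $q\ge2$ and $\theta=1-2/q$. For every wiring of Bob,*
$$\sum_{(S,\tau)}(q-1)^{-|S|}\,\frac{v(S,\tau)^2}{\mu(S,\tau)^\theta}\le E[G^2].$$

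*Proof.* We use induction on $K$. For $K=0$, both sides equal $G^2$.

For $K\ge1$, suppose that the root of Bob's tree uses box $j$ with input $t_0$. The two subtrees, for $b_j=1$ and $b_j=-1$, are wirings of the remaining boxes. Let $(G_+,v_+,\mu_+)$ and $(G_-,v_-,\mu_-)$ be their quantities.

Fix a pattern $(S,\tau)$ on the remaining boxes. Let $(S',\tau')$ be its extension by box $j$ with index $t_0$. Evaluating $v_\pm$ and $\mu_\pm$ at $(S,\tau)$, we have
$$v(S,\tau)=\frac{v_++v_-}2,\qquad v(S',\tau')=\frac{v_+-v_-}2,$$
$$\mu(S,\tau)=\mu(S',\tau')=\frac{\mu_++\mu_-}2.$$
Every extension by box $j$ with an index other than $t_0$ has $\mu=0$.

By Lemma 5 in the Appendix, the patterns $(S,\tau)$ and $(S',\tau')$ together contribute at most
$$(q-1)^{-|S|}\cdot\frac12\left(\frac{v_+^2}{\mu_+^\theta}+\frac{v_-^2}{\mu_-^\theta}\right).$$
We sum over $(S,\tau)$ and apply the induction hypothesis to each subtree. The total is at most $\frac12\big(E[G_+^2]+E[G_-^2]\big)=E[G^2]$. ∎

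### D. The communication lower bound

We now prove Theorem 3. Its hypothesis can be written as
$$\beta^2(q-1)\le N^{-(1-\theta)},\qquad\theta=1-2/q.$$

Let $w$ be any real array indexed by patterns, and let $v,\mu$ come from a wiring of Bob with $|G|\le1$. Then
$$\begin{aligned}
\Big|\sum_{(S,\tau)}\beta^{|S|}wv\Big|^2
&\overset{(i)}\le\sum_{(S,\tau)}\big(\beta^2(q-1)\big)^{|S|}\,w^2\mu^\theta\\
&\overset{(ii)}\le\sum_{(S,\tau)}\big(w^2\mu\big)^\theta\big(w^2N^{-|S|}\big)^{1-\theta}\\
&\overset{(iii)}\le\Big(\sum_{(S,\tau)}w^2\mu\Big)^{\theta}\Big(\sum_{(S,\tau)}w^2N^{-|S|}\Big)^{1-\theta}.
\end{aligned}$$
Here $(i)$ follows from the Cauchy–Schwarz inequality and Lemma 4, $(ii)$ from the hypothesis, and $(iii)$ from Hölder's inequality.

In the last line, the first sum is the mean of $\|w\|_{\mathbf t}^2$ when $\mathbf t$ is Bob's vector of inputs $\mathbf t(\mathbf b)$. The second sum is the mean of $\|w\|_{\mathbf t}^2$ for uniform $\mathbf t\in[N]^K$, which we denote by $E_{\mathbf t}$. Since $(1-\theta)/2=1/q$, we conclude that
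$$\max_{\mathbf t}\|w\|_{\mathbf t}\le1\quad\Longrightarrow\quad\Big|\sum_{(S,\tau)}\beta^{|S|}wv\Big|\le\big(E_{\mathbf t}\|w\|_{\mathbf t}^2\big)^{1/q}.\tag{5}$$

Now fix the shared randomness of the protocol and a transcript $z$. Each input $x$ determines a wiring of Alice with output function $F_z$, and hence an array $u_x$. Each input $y$ likewise determines an array $v_y$. Define
$$w_y=E_x\big[f(x,y)\,u_x\big].$$

By Lemma 3 and the triangle inequality, $\|w_y\|_{\mathbf t}\le1$ for all $y$ and $\mathbf t$. Applying the definition of the operator norm to each pattern separately, and then Lemma 3, we also get
$$E_y\|w_y\|_{\mathbf t}^2\le\sigma(f)^2\,E_x\|u_x\|_{\mathbf t}^2\le\sigma(f)^2.$$
Therefore, by (4), (5) and Jensen's inequality,
$$\begin{aligned}
\big|E[f(x,y)F_zG_z]\big|
&=\Big|E_y\sum_{(S,\tau)}\beta^{|S|}w_yv_y\Big|\\
&\le E_y\big(E_{\mathbf t}\|w_y\|_{\mathbf t}^2\big)^{1/q}\le\sigma(f)^{2/q}.
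\end{aligned}$$

Summing over the $2^m$ transcripts in (2) and averaging over the shared randomness proves the first claim of Theorem 3. The matrix of $(-1)^{x\cdot y}$ is a Hadamard matrix, so it has $\sigma(f)=2^{-n/2}$. This gives the second claim. ∎

### E. The threshold

We can now prove Theorem 1. If $\beta\le\beta_0(N)$, Theorem 3 shows that the inner product function needs linear communication. Hence $\beta_c(N)\ge\beta_0(N)$.

For the upper bound, consider the following Gaussian strategy, with $k=N$ and a single box:

1. Alice enters the table $s_t=\operatorname{sgn}X_t$ and outputs $a$.
2. Bob enters the index $T$ that maximizes $|Y_t|$, with ties broken by a fixed rule, and outputs $b\operatorname{sgn}Y_T$.

The cells are polyhedral, so the strategy has finite reading precision. Its correlation is
$$c(X,Y)=\beta\operatorname{sgn}(X_T)\operatorname{sgn}(Y_T).$$
In (3) the vectors $X$ and $Y$ are independent, so only coordinate $T$ contributes to the inner product. We obtain
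$$\varphi'(0)=\beta\,E|X_1|\,E|Y_T|=\beta\sqrt{2/\pi}\;M_N.$$
By Theorem 2, the box collapses communication complexity whenever this number exceeds one.

It remains to evaluate the two bounds. Taking $q=5/2$ gives $\beta_0(N)\ge\sqrt{2/3}\,N^{-2/5}$. This exceeds $N^{-1/2}$ exactly when $N>(3/2)^5\approx7.6$.

For $N\ge3$, taking $q=2\ln N$ gives $\beta_0(N)\ge(2e\ln N)^{-1/2}$. Finally, $M_N=(1+o(1))\sqrt{2\ln N}$ [17]. ∎

## V. Extension to General XOR Games

The index box can simulate every XOR box with $N$ inputs for Bob and $|C(s,t)|\le\beta$. On input $s$, Alice enters a table of independent signs whose entry $t$ has mean $C(s,t)/\beta$. Theorem 3 therefore holds for all such boxes, and even when different ones are used together. This proves the non-collapse claim of Theorem 4.

For the other claim, take any quantum XOR box $C(s,t)=\langle\alpha_s,\gamma_t\rangle$. Applying the operator norm bound to each coordinate of the vectors, followed by the Cauchy–Schwarz inequality, gives
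$$E_{s,t}\big[\Gamma(s,t)C(s,t)\big]\le\sigma(\Gamma)\,\big(E|\alpha_s|^2\,E|\gamma_t|^2\big)^{1/2}\le\sigma(\Gamma).$$
The box $C=\beta\Gamma$ attains the value $\beta>\sigma(\Gamma)$. This completes the proof of Theorem 4. ∎

For the index game $\Gamma(s,t)=s_t$, the columns are orthogonal and $\sigma(\Gamma)=N^{-1/2}$. This justifies the claim left open in Example 2.

**Example 3.** Let $\Gamma(s,t)=(-1)^{s\cdot t}$ on $k$-bit questions. The quantum bias is at most $2^{-k/2}$, while for $k\ge2$ no collapse occurs up to bias $(2ek\ln2)^{-1/2}$.

The sharper value $\beta_0(2^k)$ gives a gap already for $k=3$. With eight questions per party, every bias in the interval $(0.3536,\,0.3553]$ is non-quantum and non-collapsing.

**Example 4.** A uniformly random $N\times N$ sign matrix has operator norm $O(\sqrt N)$ with probability tending to one [17]. For almost every large XOR game, then, nontrivial communication complexity permits a bias that exceeds the quantum value by a factor of order at least $\sqrt{N/\log N}$.

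## VI. Concluding Remarks

We have shown that nontrivial communication complexity does not imply Tsirelson's bounds for XOR games, and does not imply information causality. For index boxes, the collapse begins at bias of order $1/\sqrt{\log N}$, far above the quantum value $1/\sqrt N$.

Theorems 2 and 3 together have a further consequence. A box $I(N,\beta)$ with $\beta\le\beta_0(N)$ has Gaussian gain at most one. No wiring of such boxes increases a weak Gaussian correlation to first order, even though the same boxes may violate information causality without bound.

Three questions are left open:

1. Our lower bound does not exceed the quantum value for $N\le7$. In particular, we do not decide the case of noisy PR boxes with $1/\sqrt2<\beta\le\sqrt{2/3}$. Theorem 2 shows that this case is equivalent to deciding whether their Gaussian gain exceeds one.
2. The asymptotic constants in Theorem 1 differ by the factor $\sqrt{\pi e/2}\approx2.07$.
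3. As in [5], our parties hold boxes and shared randomness. We have not proved Theorem 3 when they also share entanglement.

## Appendix

We use Bonami's two-point inequality [14], [15, Ch. 9]. For $1\le p\le2$ and real $\alpha,\gamma$, it states that
$$\alpha^2+(p-1)\gamma^2\le\left(\frac{|\alpha+\gamma|^p+|\alpha-\gamma|^p}{2}\right)^{2/p}.\tag{6}$$

**Lemma 5.** *Let $q\ge2$ and $\theta=1-2/q$. Let $v_\pm\in\mathbb R$ and $\mu_\pm\ge0$, with $\mu=(\mu_++\mu_-)/2>0$. Assume that $v_\pm=0$ whenever the corresponding $\mu_\pm$ is zero, and read the corresponding fraction below as zero. Then*
$$\frac1{\mu^\theta}\left[\Big(\frac{v_++v_-}2\Big)^2+\frac1{q-1}\Big(\frac{v_+-v_-}2\Big)^2\right]\le\frac12\left(\frac{v_+^2}{\mu_+^\theta}+\frac{v_-^2}{\mu_-^\theta}\right).$$

*Proof.* For $q=2$ this is an identity, so assume $q>2$. Put $p=q/(q-1)$, so that $p-1=1/(q-1)$ and $\theta=(2-p)/p$. Let $\operatorname{avg}$ denote the average over the two signs.

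By (6), the bracket is at most $(\operatorname{avg}|v_\pm|^p)^{2/p}$. Hölder's inequality with exponents $2/p$ and $2/(2-p)$ gives
$$\begin{aligned}
\operatorname{avg}|v_\pm|^p
&=\operatorname{avg}\left[\Big(\frac{v_\pm^2}{\mu_\pm^\theta}\Big)^{p/2}\mu_\pm^{(2-p)/2}\right]\\
&\le\Big(\operatorname{avg}\frac{v_\pm^2}{\mu_\pm^\theta}\Big)^{p/2}\mu^{(2-p)/2}.
\end{aligned}$$
Raising both sides to the power $2/p$ and dividing by $\mu^\theta$ proves the lemma. ∎
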